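# Droplet theory for the Ising model at all subcritical temperatures: the essential singularity and the condensation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $d\ge2$ and at every temperature below the critical one, the Ising pressure has no analytic continuation through zero field. We identify the exact exponential growth constant of its derivatives in terms of the Wulff crystal, as predicted by droplet theory. We also prove the Biskup–Chayes–Kotecký threshold for droplet formation in all dimensions, and obtain the mesoscopic droplets that Alexander, Biskup and Chayes anticipated in solutions.

## 1. Results

Fix $d\ge2$ and $\beta>\beta_c(d)$, and put $\alpha=(d-1)/d$. The Ising weight is $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$. Its pressure $f(h)$ is smooth on $[0,\infty)$ (see §5). Write
$$a_k=f^{(k)}(0+),\qquad m=a_1,\qquad \chi=a_2 .$$
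Thus $m$ is the spontaneous magnetization and $\chi$ the susceptibility. Let $w$ be the surface free energy of the Wulff crystal of unit volume.

### Previous results

*The singularity.* Andreev, Fisher and Langer [An, Fi, La] predicted that droplets of the opposite phase prevent analytic continuation of $f$ into the metastable region. Isakov [Is] proved this at sufficiently low temperature, with derivatives of order $(k!)^{d/(d-1)}$ up to exponential factors. Friedli and Pfister [FP] extended the non-analyticity to general two-phase models, again at low temperature. To my knowledge the result was not known outside the perturbative regime, even for $d=2$, and the exact exponential factor was not known at any positive temperature. The non-perturbative results [Ot, DG] concern analyticity in the temperature.

*Droplet formation.* Biskup, Chayes and Kotecký predicted a sharp threshold for the appearance of a droplet in every dimension [BCK1]. They proved it for $d=2$ [BCK2], building on [DS, IS]. For $d\ge3$, the sharp surface-order results [Bo1, CP] concern macroscopic droplets only.

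*Solutions.* Alexander, Biskup and Chayes [ABC] showed that a macroscopic droplet appears abruptly when the salt concentration is of order $1/L$. They anticipated mesoscopic droplets at larger concentrations.

### New results

**Theorem 1.** For every $d\ge2$ and $\beta>\beta_c$, we have $(-1)^ka_k>0$ for all large $k$, and
$$\lim_{k\to\infty}\left(\frac{|a_k|}{(k!)^{d/(d-1)}}\right)^{1/k}=2m\left(\frac{d}{(d-1)\,w}\right)^{d/(d-1)} .$$
In particular, $f$ has no analytic continuation from $h>0$ through $h=0$.

The next two theorems concern the torus $\mathbb T=(\mathbb Z/L\mathbb Z)^d$. Put $K=\lceil\log^2L\rceil$. Couple the spins with their Fortuin–Kasteleyn (FK) clusters, and let $H$ be the set of minus spins whose cluster has diameter at least $K$. A droplet of volume $u$ contributes about $mu$ points to $H$. Define
$$\Phi_\Delta(\lambda)=\lambda^\alpha+\Delta(1-\lambda)^2,\qquad \Delta_c=\tfrac1d\left(\tfrac{d+1}2\right)^{(d+1)/d}.$$
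For $\Delta\ne\Delta_c$, the function $\Phi_\Delta$ has a unique minimizer $\lambda_\Delta$ on $[0,\infty)$. It equals $0$ for $\Delta<\Delta_c$ and exceeds $2/(d+1)$ for $\Delta>\Delta_c$ [BCK1].

**Theorem 2.** Let $h=0$, let $n_0=mL^d-2mv$ be a possible value of the total magnetization, and suppose that
$$\frac{2m^2v^{(d+1)/d}}{\chi\, wL^d}\to\Delta\in(0,\infty).$$
The magnetization equals $n_0$ with probability $\exp\{-wv^\alpha(\min\Phi_\Delta+o(1))\}$. Conditionally on this event:

1. If $\Delta<\Delta_c$, then $H=\emptyset$ with probability tending to one.
2. If $\Delta>\Delta_c$, then $|H|/(mv)\to\lambda_\Delta$ in probability. For each $\varepsilon>0$ there is $A$ such that, with probability tending to one, a single cube of side $Av^{1/d}$ contains at least $(1-\varepsilon)|H|$ points of $H$.

In the model of [ABC], $sL^d$ salt particles occupy distinct sites, and each particle on a minus spin (ice) has weight $e^{-\kappa}$, with $\kappa>0$ fixed. Define $q_\pm\in(0,1)$ by
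$$\frac{q_+}{1-q_+}=e^\kappa\frac{q_-}{1-q_-},\qquad \frac{1+m}2q_++\frac{1-m}2q_-=s .$$
The bulk freezing line is $h_+=\frac12\log\frac{1-q_+}{1-q_-}$. Put
$$\chi_s=2\,\frac{(1+m)q_+(1-q_+)+(1-m)q_-(1-q_-)}{(q_+-q_-)^2}.$$

**Theorem 3.** Let $L^{-1+\eta}\le s\le1-\eta$ for a fixed $\eta>0$. Let $h=h_+-2mv/(\chi_sL^d)$, where
$$\frac{2m^2v^{(d+1)/d}}{(\chi+\chi_s)\,wL^d}\to\Delta\in(0,\infty)\setminus\{\Delta_c\}.$$
Then $|H|/(mv)\to\lambda_\Delta$ in probability.

Since $\chi_s\asymp1/s$, ice first appears abruptly, with volume of order $(L^d/s)^{d/(d+1)}$. Theorems 2 and 3 are proved for periodic boundary conditions, and do not identify the shape of the droplet.

### Method

We construct a $\sigma$-field $\mathcal G$ that records the droplets, such that the *conditional* generating function of the magnetization has no zeros for complex fields of size $(\log L)^{-C}$. The partition function becomes a positive mixture of nearly pure exponentials. A mesoscopic Wulff theorem determines the mixing measure, and positivity rules out cancellations.

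Several ideas are borrowed. Dynamics as a source of independence follows [HS, Ot]. The stability estimate in Lemma 3.3 adapts [MO], and Lemma 3.4 is inspired by Beck's treatment of the local lemma [Be]. The saddle point in §6 goes back to Isakov.

## 2. Published inputs

Distances are in the sup-norm, and $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. Positive constants $c,C$ do not depend on $L$, which is always large. Let $\phi^\xi_\Lambda$ be the FK-Ising measure with $p=1-e^{-2\beta}$ and boundary condition $\xi$, where $1$ is wired and $0$ is free. Let $\phi$ be the measure on $\mathbb T$. We freely use monotonicity, finite energy and the Edwards–Sokal coupling.

**(M) Weak mixing** [DGR]. For an edge $e$ at the origin,
$$\phi^1_{\Lambda_r}(e\text{ open})-\phi^0_{\Lambda_r}(e\text{ open})\le Ce^{-cr}.$$
By monotone coupling, conditions imposed at distance more than $r$ from an edge set $S$ change its law by at most $C|S|e^{-cr}$ in total variation.

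**(U) Local uniqueness** [Pi, Bo2]. Call $\Lambda_r$ *crossed* if the configuration in it has a cluster that touches all faces and contains every open path of diameter at least $r$. Then $\phi^\xi_{\Lambda_{2r}}(\Lambda_r\text{ is crossed})\ge1-Ce^{-cr}$ for all $\xi$.

For $d=2$, (M) and (U) follow from duality and subcritical exponential decay [DRT]. The crossing clusters of two crossed boxes with neighbouring centres meet. The same holds for $\Lambda_r$ and $\Lambda_{r+1}$, so finite clusters in $\mathbb Z^d$ have exponential diameter tails.

**(W) Macroscopic Wulff theorem** ([Io] for $d=2$; [Bo1, CP] with [Bo2, Bo3] for $d\ge3$). Let $\mu_Q^+$ be the zero-field Ising measure with plus boundary condition in a cube $Q$ of side $\ell$. There is $t_0>0$ such that, for $0<t<t_0$,
$$\lim_{\ell\to\infty}\ell^{1-d}\log\mu^+_Q\Big(\sum_{x\in Q}\sigma_x\le m(1-2t)\ell^d\Big)=-wt^\alpha .$$

**(KP) Cluster expansion** [KP]. Take as polymers the connected vertex sets of a finite graph of bounded degree, two being compatible if they are disjoint and non-adjacent. Suppose each polymer $\gamma$ has complex weight of modulus at most $\varepsilon_0^{|\gamma|}$, where $\varepsilon_0$ depends only on the degree bound. Then the partition function is $\exp\sum_X\psi_X$, summed over connected sets $X$. Each $\psi_X$ is an analytic function of the weights of the polymers in $X$, and $\sum_{X\ni i}|\psi_X|e^{|X|}\le1$ for every vertex $i$.

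## 3. Conditioning on the droplets

### 3.1 Blocks

For a scale $r$, partition each coordinate into intervals of between $r$ and $2r$ sites. Their products are the blocks $B_z$. Let $B_z^j=\bigcup_{|y-z|\le j}B_y$. Blocks $y,z$ are *adjacent* if $|y-z|=1$.

A cluster, and each of its vertices, is *long* if its diameter is at least $r$. The block $z$ is *regular* if $B_z$ contains a long vertex and all long vertices of $B_z^1$ are connected inside $B^2_z$. This depends only on the edges in $B_z^2$.

**Lemma 3.1.** Given all edges not in $B_z^2$, the block $z$ is irregular with probability at most $Ce^{-cr}$.

*Proof.* Suppose that all boxes $x+\Lambda_{\lfloor r/3\rfloor}$, $x\in B^1_z$, are crossed. Their crossing clusters form a connected set of diameter at least $r$, which meets $B_z$ and contains all long vertices of $B_z^1$. Apply (U). ∎

Unless stated otherwise, $r=K$.

Let $\mathcal Z$ be a set of blocks outside which all blocks are regular. The *terminals* are the vertices in blocks of $\mathcal Z$, together with the blocks outside $\mathcal Z$. A block terminal belongs to the cluster of its long vertices.

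**Lemma 3.2.** Which terminals belong to the same cluster is determined by $\mathcal Z$ and the edges in the sets $B_z^1$, $z\in\mathcal Z$.

*Proof.* Form a graph on the terminals by joining:

- adjacent block terminals;
- a long vertex terminal and each block terminal adjacent to its block;
- two vertex terminals that share an open edge or a non-long cluster.

The stated data determine this graph, and joined terminals lie in one cluster. Conversely, take an open path in a long cluster and replace each non-terminal vertex by its block. This gives a walk in the graph. ∎

### 3.2 A dynamical sample

Start from $\omega_0\sim\phi$ and perform sweeps $t=1,\dots,L$. In each sweep, go through the blocks $z$ in a fixed order and resample the set $E_z$ of edges in $B_z^1$ from its conditional law. The configuration always has law $\phi$.

Reveal the new edges one at a time using independent uniform variables. The update is then a random increasing map $U_{z,t}$ from boundary partitions to configurations on $E_z$. These maps are independent and finite-valued.

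For $t\ge2$, the *variables of* $(z,t)$ are the $U_{y,t'}$ with $|y-z|\le4$ and $t'\in\{t-1,t\}$. Define an upper chain that is all open at the start of sweep $t-1$. It uses these variables, and replaces every other update by opening all of its edges. Define a lower chain in the same way with "closed". The true chain lies between the two.

Call $(z,t)$ *settled* if, at all times of sweep $t$ including its start and end, the two chains agree in $B_z^2$ and make $z$ regular. This event depends only on the variables of $(z,t)$. On it, these variables determine the true configuration in $B_z^2$ throughout sweep $t$.

**Lemma 3.3.** $\mathbb P((z,t)\text{ is not settled})\le e^{-cK}$.

*Proof.* Consider a genuine update of a set $E$, an edge $e\in E$, and the box $\Lambda$ of radius $r_1=\lfloor5^{-d-2}K\rfloor$ around an endpoint of $e$. We claim that
$$\mathbb P(\text{the chains differ at }e\text{ afterwards})\le\mathbb P(\text{they differ in }\Lambda\text{ before})+Ce^{-cK}.\tag{1}$$

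Let $\omega$ be the true configuration before the update. For $i=0,1$, let $\pi^i(\omega)$ be the probability that $e$ is open under $\phi^i_\Lambda$ conditioned to equal $\omega$ on the edges of $\Lambda$ outside $E$. If the chains agree in $\Lambda$, they equal $\omega$ there. They then differ at $e$ afterwards with probability at most $\pi^1(\omega)-\pi^0(\omega)$, a quantity that is always nonnegative. Both $\pi^i$ are increasing and $\omega\sim\phi$, so
$$\mathbb E[\pi^1-\pi^0]\le\phi_\Lambda^1[\pi^1]-\phi_\Lambda^0[\pi^0]=\phi^1_\Lambda(e\text{ open})-\phi^0_\Lambda(e\text{ open}).$$
Now (M) gives (1).

Fix $y$ with $|y-z|\le2$. By (M), just after the update $(y,t-1)$ the chains agree within distance $K/2$ of $B_y$, except with probability $e^{-cK}$. At most $2\cdot5^d$ later updates in the two sweeps touch this region, and all of them are genuine. Apply (1) to each, shrinking the region by $r_1+1$ each time. Except with probability $e^{-cK}$, the chains agree on all edges meeting $B_y$ throughout sweep $t$.

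Regularity follows from stationarity and Lemma 3.1. The union bound over at most $L^d+1$ times is harmless because $K\gg\log L$. ∎

We need failure to remain unlikely after some of the variables have been revealed.

**Lemma 3.4.** Let $V_1,\dots,V_n$ be independent and finite-valued. Let $E$ be an event determined by them, with $\mathbb P(E)\le\varepsilon^{n+1}<1$. There is an event $E^*\supset E$, determined by them, with $\mathbb P(E^*)\le2^n\varepsilon$ and
$$\mathbb P(E^*\mid V_J=u_J)\le2^n\varepsilon\qquad\text{for all }u\notin E^*\text{ and }J\subset\{1,\dots,n\}.$$

*Proof.* Put $E_S=\{\mathbb P(E\mid V_S)>\varepsilon^{n+1-|S|}\}$ and $E^*=\bigcup_SE_S$. The full set $S$ gives $E_S=E$. We have $E_\emptyset=\emptyset$, and Markov's inequality gives $\mathbb P(E_S)\le\varepsilon$ otherwise.

Let $u\notin E^*$. If $S\subset J$, then $\mathbb P(E_S\mid V_J=u_J)=0$. Otherwise, independence and Markov's inequality bound it by
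$$\frac{\mathbb P(E\mid V_{S\cap J}=u_{S\cap J})}{\varepsilon^{n+1-|S|}}\le\varepsilon^{|S|-|S\cap J|}\le\varepsilon.\qquad∎$$

Apply this to the event that $(z,t)$ is not settled, with $n=2\cdot9^d$ and $\varepsilon=e^{-cK}$. Call $(z,t)$ *bad* if $E^*$ occurs and *good* otherwise. Declare every $(z,1)$ bad. Let $\mathcal B$ be the set of bad indices, and let $N$ be the number of them with $t\ge2$.

Join two indices if they share a variable. This *dependency graph* has bounded degree, so any $j$ indices include at least $cj$ independent ones. A union bound gives
$$\mathbb P(N\ge j)\le e^{-cKj}.\tag{2}$$

### 3.3 Spins and the $\sigma$-field

Let $\omega$ now denote the final configuration. Call a block $z$ good if $(z,L)$ is good. The long vertices in a connected component of good blocks lie in one cluster. The *giant* is this cluster for the largest component, with ties broken by a fixed rule.

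Every other component contains at most half of the blocks and is bounded by bad blocks. The isoperimetric inequality on the torus therefore shows that
$$\text{all but }CN^{1/\alpha}\text{ blocks belong to the largest good component.}\tag{3}$$
By (2),
$$\mathbb P(\text{the giant is absent or has diameter}<L/10)\le\exp(-cL^{d-1}/K^d).\tag{4}$$

Attach independent fair signs to all vertices and all blocks. Regard the vertex signs in $B_z$ as part of $U_{z,L}$. Colour the clusters as follows:

- The giant is plus.
- Any other long cluster that meets a good block takes the sign of the first such block.
- Every remaining cluster takes the sign of its first vertex.

The non-giant clusters receive independent fair signs. So the resulting configuration $\sigma$, multiplied by an independent global sign, is the zero-field Ising model on $\mathbb T$.

Let $M=\sum_x\sigma_x$, let $H$ be the set of long minus vertices, and put
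$$Y=|H|,\qquad \widetilde M=M+2Y .$$
Thus $\widetilde M$ counts every long vertex as plus. If $N=0$, then $Y=0$.

Call $U_i$ *frozen* if $i$ is within space-time distance $10$ of $\mathcal B$. Let $\mathcal G$ be generated by $\omega_0$, the block signs, $\mathcal B$, and the frozen variables.

**Lemma 3.5.** The following are $\mathcal G$-measurable: the spin of the long cluster of each good block and, for each vertex in a bad block, its spin and whether it is long.

*Proof.* Take two outcomes in the same atom of $\mathcal G$. Let $\mathcal B_t=\{y:(y,t)\in\mathcal B\}$. We show by induction on time that, during sweep $t$, the two configurations agree on every edge meeting a block $y$ within distance $5$ of $\mathcal B_t$.

This is clear for $t=1$. It is also clear when $(y,t)$ is good, because its variables are frozen.

Let $y\in\mathcal B_t$ with $t\ge2$. There is agreement at the start of the sweep: either $(y,t-1)$ is bad and the induction applies, or it is good with frozen variables. An update $(z,t)$ that affects an edge meeting $B_y$ has $|z-y|\le1$, so $U_{z,t}$ is frozen. Close $E_z$ in both configurations and apply Lemma 3.2 with
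$$\mathcal Z=\mathcal B_t\cup\{y':|y'-z|\le3\}.$$
The boundary partitions for the update coincide, hence so do its results. This completes the induction.

Finally apply Lemma 3.2 to $\omega$ with $\mathcal Z=\mathcal B_L$. The vertex signs in and next to bad blocks are frozen, so the colouring rule gives the claim. ∎

For $S\subset\mathbb T$ put $\bar Y_S=\mathbb E[\,|H\cap S|\mid\mathcal G]$. Write $\bar Y=\bar Y_{\mathbb T}$ and $\rho=K^{-d-1}$.

**Proposition 3.6.** For each $S\subset\mathbb T$ and all complex $|a|,|b|\le\rho$,
$$\mathbb E\big[e^{a\widetilde M+b|H\cap S|}\,\big|\,\mathcal G\big]=e^{F(a)+\Psi_S(a,b)} .$$
Both $F$ and $\Psi_S$ are analytic and vanish at the origin. The function $F(a)=\log\mathbb E[e^{aM}\mid N=0]$ is deterministic, and
$$|F|\le2L^d,\qquad|\Psi_S(a,0)|\le C(N+1),\qquad|\Psi_S(a,b)|\le C(N+1+\bar Y).$$

*Proof.* Fix an atom of $\mathcal G$. Let $\mathbb E'$ integrate the unfrozen variables with their product law, keeping the frozen ones fixed. The frozen variables already force the indices in $\mathcal B$ to be bad. Hence the conditional law is this product law conditioned on all $i\notin\mathcal B$ being good.

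By Lemma 3.5, the bad blocks contribute to $a\widetilde M+b|H\cap S|$ a $\mathcal G$-measurable term of modulus at most $CN$.

A good block $z$ contributes a function $g_{z,L}$ of the variables of $(z,L)$, with $|g_{z,L}|\le C/K$. Its $a$-part is the same function on all atoms. Its $b$-part vanishes unless $z$ belongs to the set $\mathcal M$ of good blocks whose long cluster is minus. Since $\mathcal M$ is $\mathcal G$-measurable and $|\mathcal M|\le Y$, we have $|\mathcal M|\le\bar Y$.

Put $g_{z,t}=0$ for $t<L$. Apart from the measurable term, the conditional expectation equals $Z(a,b)/Z(0,0)$, where
$$Z(a,b)=\mathbb E'\prod_{i\notin\mathcal B}(1+f_i),\qquad f_i=\mathbf 1_{\{i\text{ good}\}}e^{g_i}-1 .$$
We have $|f_i|\le1$, and Lemma 3.4 gives $\mathbb E'|f_i|\le C/K$.

Set $f_i=0$ on $\mathcal B$ and expand the product. This gives a polymer partition function on the dependency graph, with weights $\mathbb E'\prod_{i\in\gamma}f_i$. Selecting an independent subset of $\gamma$ bounds each weight by $(C/K)^{c|\gamma|}$. So (KP) applies:
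$$\log\frac{Z(a,b)}{Z(0,0)}=\sum_X\big(\psi_X(a,b)-\psi_X(0,0)\big).$$
Only sets $X$ meeting the layer $t=L$ contribute.

The same expansion gives $F(a)$, if we freeze nothing, include all indices with $t\ge2$, and take $b=0$. This proves $|F|\le2L^d$.

The terms of the two expansions coincide unless $X$ contains an index with a frozen variable or, when $b\ne0$, an index in $\mathcal M\times\{L\}$. Outside the first $12$ layers, at most $CN$ indices have a frozen variable. Sets joining those layers to the last one contribute at most $CL^de^{-L}\le1$. The bounds on $\Psi_S$ now follow from (KP). ∎

Write $\Psi=\Psi_{\mathbb T}$. Since $\partial_b\Psi_S(0,0)=\bar Y_S$, Cauchy's estimates give
$$|\Psi(a,b)-b\bar Y|\le C\tau(N+1)+C\tau^2\bar Y,\qquad\tau=(|a|+|b|)/\rho\le\tfrac12 .\tag{5}$$
They also give $|\Psi_S(0,b)-b\bar Y_S|\le C\rho^4(N+1+\bar Y)$ for $b=\pm\rho^3$. Use the exponential Chebyshev inequality on $\{N\le y\}$, and (2) on its complement. For fixed $\varepsilon,\eta>0$ and all $y\ge L^\eta$, this yields
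$$\mathbb P\Big(\big||H\cap S|-\bar Y_S\big|>\varepsilon(y+\bar Y)\Big)\le3e^{-\varepsilon\rho^3y/2}.\tag{6}$$

## 4. The mesoscopic Wulff theorem

Put $I(y)=w(y/m)^\alpha$.

**Proposition 4.1.** Fix $\eta>0$. The following hold uniformly for $L^\eta\le y\le L^{d-\eta}$.

1. Both $\mathbb P(Y\ge y)$ and $\mathbb P(\bar Y\ge y)$ equal $e^{-(1+o(1))I(y)}$.
2. Given $\theta,\varepsilon\in(0,1)$, let $A$ be large enough. The event that $y\le Y\le2y$ and every cube of side $\lceil Ay^{1/d}\rceil$ contains at most $\theta y$ points of $H$ has probability at most $\exp\{-(1-\varepsilon)\theta^{-1/d}I(y)\}$.

*Proof.* Let $\ell=\lceil Ay^{1/d}\rceil$ with $A$ a large constant. Call a probability *negligible* if it is eventually below $e^{-B\ell^{d-1}}$ for every $B$. The right sides of (4) and (6) are negligible. By (6), it suffices to prove part 1 for $Y$.

Let $Q$ be a cube of side $\ell$, with inner vertex boundary $\partial Q$ and $4K$-neighbourhood $Q^+$. Let $\mathcal D_Q$ be the family of long clusters contained in $Q\setminus\partial Q$, and $Y_Q$ their total size. Let $Z_Q$ be the number of vertices of $Q$ connected to $\partial Q$. These depend only on the edges in $Q$.

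**Step 1: a rough bound.** For all $\xi$ and $t>0$,
$$\phi^\xi_{Q^+}\Big(\sum_{D\in\mathcal D_Q}|D|^\alpha\ge t\Big)\le e^{-c\max(K,t)}.\tag{7}$$

As in [KZ], use blocks of a large fixed scale $r_0$. Let $\Gamma(D)$ be the exterior vertex boundary of the set of blocks meeting $D$. It is connected for our adjacency [Ti] and has at least $cK$ elements. Isoperimetry gives $|D|^\alpha\le C|\Gamma(D)|$. Its blocks are irregular, because a regular block adjacent to a block meeting $D$ meets $D$ itself.

Each block belongs to boundedly many $\Gamma(D)$. So the sum in (7) is at most $C|\Gamma|$, where $\Gamma=\bigcup_D\Gamma(D)$.

If $|\Gamma|=n$, then $\Gamma$ has at most $n/(cK)$ components. Since $K\gg\log L$, there are at most $C_d^n$ possibilities for $\Gamma$, with $C_d$ depending only on $d$. By Lemma 3.1, for $r_0$ large, each consists of irregular blocks with probability at most $(2eC_d)^{-n}$. This proves (7).

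Call $D\in\mathcal D_Q$ *big* if $|D|>\ell^{d-1/2}$. There are at most $\sqrt\ell$ big clusters. By (7), the others have total size $o(\ell^d)$ except with negligible probability.

**Step 2: density.** For fixed $\varepsilon>0$ and any boundary condition on $Q$, except with negligible probability,
$$|Z_Q+Y_Q-m\ell^d|\le\varepsilon\ell^d.\tag{8}$$
Indeed, up to $o(\ell^d)$, the sum $Z_Q+Y_Q$ counts long vertices. Tile $Q$ by cubes of side $K^2$. Discard the remainder and the vertices within $2K$ of a tile boundary. By (M), given all edges outside its tile, each remaining vertex is long with probability $m+o(1)$. Azuma's inequality bounds the failure probability by $\exp(-c\ell^d/K^{2d})$.

**Step 3: changing the boundary condition.** For every configuration $\zeta$ in $Q$ and every $\xi$,
$$\phi^\xi_{Q^+}(\zeta)\le2\phi^1_{Q^+}(\zeta).\tag{9}$$

Let $u$ be the configuration in the shell of vertices at distance between $K$ and $3K$ from $Q$. Apply (U) to the boxes of radius $K$ centred at distance $2K$ from $Q$. With probability $1-o(1)$, at most one cluster of $u$ crosses the shell. For such $u$, the conditional law inside the shell does not depend on $\xi$. By Bayes' formula,
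$$\phi^\xi(\zeta)\frac{\phi^\xi(u\mid\zeta)}{\phi^\xi(u)}=\phi^1(\zeta)\frac{\phi^1(u\mid\zeta)}{\phi^1(u)} .$$
By (M), the four laws of $u$ appearing here are within $o(1)$ in total variation. So for some such $u$, the four probabilities agree up to factors $1+o(1)$. This proves (9).

**Step 4: the sharp bound in one cube.** Fix $\delta>0$. For $\delta\ell^d\le j\le\frac12mt_0\ell^d$,
$$\phi^\xi_{Q^+}(Y_Q\ge j)\le e^{-(1-o(1))I(j)}.\tag{10}$$

By (9) we may take $\xi=1$. Colour the clusters to obtain the Ising model with plus boundary condition. With conditional probability at least $2^{-\sqrt\ell-1}$, all big clusters are minus and the non-long interior clusters have total spin at most $0$. Suppose also that $Y_Q\ge j$. Outside the negligible events of Steps 1 and 2, the latter applied to $Q^+$, the magnetization is then at most $m\ell^d-2j+2\varepsilon\ell^d$. Apply (W) and let $\varepsilon\to0$. Uniformity in $j$ follows from monotonicity.

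**Step 5: the lower bound.** Under the coloured measure $\phi_Q^1$, the magnetization is at least $Z_Q-Y_Q$ plus the total spin of the non-long interior clusters. By Hoeffding's inequality, that total exceeds $-\varepsilon\ell^d$ except with negligible probability. Together with (8) and (W), this gives
$$\phi^1_Q\big(Z_Q\le(m-2\varepsilon)\ell^d-y\big)\ge e^{-(1+o(1))I(y+3\varepsilon\ell^d)} .$$

The event is decreasing, so the same bound holds under $\phi$. On this event, outside a negligible one, the big clusters have total size at least $y$ by Steps 1 and 2, and none is the giant by (4). They are then all minus with conditional probability at least $2^{-\sqrt\ell}$. Letting $\varepsilon\to0$ gives $\mathbb P(Y\ge y)\ge e^{-(1+o(1))I(y)}$.

**Step 6: cutting the torus.** For $\theta<1$, let $\mathcal E_\theta$ be the event in part 2. Let $\mathcal E_1=\{y\le Y\le2y\}$. Choose a family of cubes $Q$ with disjoint neighbourhoods $Q^+$, covering a fraction $1-o(1)$ of $\mathbb T$.

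On $\mathcal E_\theta$, averaging over translations gives a translate of the family with two properties:

- At least $(1-\varepsilon)y$ points of $H$ lie in the cubes, at distance more than $K+1$ from their boundaries.
- At most $Cy/\ell$ points of $H$ lie within distance $1$ of these boundaries.

Fix this translate. Let $E_\partial$ be the set of edges meeting $\bigcup_Q\partial Q$, and delete these edges. The remaining configuration has a family of long clusters inside the cubes, incident to at most $Cy/\ell$ edges of $E_\partial$, whose total sizes $y_Q$ in the cubes satisfy
$$\sum_Q\min(y_Q,\theta y)\ge(1-\varepsilon)y.$$
Indeed, take the long pieces of $H$ inside the cubes.

The existence of such a family depends only on edges outside $E_\partial$. Given those edges, select one family. Its incident edges in $E_\partial$ are all closed with probability at least $(1-p)^{Cy/\ell}$. Therefore
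$$\mathbb P(\mathcal E_\theta)\le L^de^{Cy^\alpha/A}\,\phi\Big(\sum_Q\min(Y_Q,\theta y)\ge(1-\varepsilon)y\Big),\tag{11}$$
with $C$ independent of $A$.

Put $b=(1-\varepsilon)I(\theta y)/(\theta y)$. For every $\xi$,
$$\phi^\xi_{Q^+}\big[e^{b\min(Y_Q,\theta y)}\big]\le1+\sum_{j=1}^{\lceil\theta y\rceil}e^{bj}\phi^\xi_{Q^+}(Y_Q\ge j)\le1+L^{-d}.$$
To see the last inequality, fix a small $\delta$. For $j\le\delta y$, use (7) and $bj\le C\delta^{1/d}j^\alpha$. For larger $j$, use (10) and $bj\le(1-\varepsilon+o(1))I(j)$. Every term is at most $e^{-cK}$.

By successive conditioning and Chebyshev's inequality, the last probability in (11) is at most $\exp\{1-(1-\varepsilon)^2\theta^{-1/d}I(y)\}$. Taking $\varepsilon$ small and $A$ large proves part 2, and also $\mathbb P(\mathcal E_1)\le e^{-(1-o(1))I(y)}$.

Sum the latter bound over dyadic multiples of $y$ up to $L^{d-\eta/2}$. Larger values of $Y$ have negligible probability by (2), since (3) gives $Y\le CK^dN^{1/\alpha}$. ∎

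**Corollary 4.2.** For all $B,\eta>0$ there is $\delta>0$ such that, for $L^\eta\le\ell\le L^{1-\eta}$,
$$\mathbb E\big[e^{N+B\bar Y/\ell};\ N\ge1,\ \bar Y\le\delta\ell^d\big]\le e^{-cK}.$$

*Proof.* If $\delta$ is small and $1\le t\le\delta\ell^{d-1}$, then $\mathbb P(\bar Y\ge t\ell)\le e^{-I(t\ell)/2}\le e^{-3Bt}$. Hence $\mathbb E[e^{2B\bar Y/\ell};\bar Y\le\delta\ell^d]\le C$. Apply Cauchy–Schwarz and (2). ∎

## 5. Cumulants on the torus

We first recall Lebowitz's argument for smoothness [Le]. In any box with plus boundary condition and $h\ge0$, the GHS inequality bounds the truncated two-point function by that of the infinite-volume plus state $\mu^+$ at $h=0$. The latter decays exponentially, by (M) and (U). The FKG inequality bounds covariances of spin products by constant multiples of sums of two-point covariances. Joint cumulants of each fixed order are therefore summable, uniformly in the box and in $h\ge0$. Hence $f\in C^\infty[0,\infty)$, and
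$$a_j=\sum_{x_2,\dots,x_j\in\mathbb Z^d}\langle\sigma_0;\sigma_{x_2};\dots;\sigma_{x_j}\rangle_{\mu^+}.\tag{12}$$

**Lemma 5.1.** Uniformly for $1\le j\le L^{1/5}$, the $j$-th cumulant of $M$ is $L^da_j+o(1)$.

*Proof.* Let $r=\lfloor\sqrt L\rfloor$. For a multiset $S$ of at most $j$ vertices, let $\mathcal F_S$ be the event that each cluster of diameter less than $r$ contains an even number of points of $S$. It depends only on edges within distance $r$ of $S$.

By (4) and Lemma 3.1 at scale $r$, the giant is the only cluster of diameter at least $r$, except with probability $e^{-cr}$. So
$$\mathbb E\prod_{x\in S}\sigma_x=\phi(\mathcal F_S)+O(e^{-cr}).$$
The analogous formula holds for $\mu^+$, by the tail bound on finite clusters. By (M), up to errors $O(e^{-cr})$:

- the moments on $\mathbb T$ and in $\mu^+$ agree when $\operatorname{diam}S\le4jr$;
- the moments factorize across any two groups at distance more than $4r$.

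A joint cumulant is a polynomial in the moments, of degree $j$, whose coefficients have total modulus at most $j^{2j}$. It vanishes if the moments factorize across a splitting into two groups.

Thus, for tuples of diameter at most $4jr$, the two joint cumulants differ by at most $(Cj)^{Cj}e^{-cr}$. Every other tuple splits into two groups at distance more than $4r$, so its torus cumulant obeys the same bound. In $\mathbb Z^d$, the same argument with $r$ proportional to $R/j$ bounds the cumulant of a tuple of diameter $R>4jr$ by $(Cj)^{Cj}e^{-cR/j}$. Sum over tuples and use (12) and $j\log L=o(r)$. ∎

## 6. Proof of Theorem 1

Take $L=k^5$ and $\ell=k^{1/(d-1)}$, so that $\ell^d=k\ell$. Put $T=2\bar Y/\ell^d$ and $\bar w=w(2m)^{-\alpha}$. Proposition 4.1 says that
$$\mathbb P(T\ge t)=e^{-(1+o(1))k\bar wt^\alpha}\qquad\text{uniformly for }1/k\le t\le k.\tag{13}$$
Let
$$\gamma=\max_{t>0}\,(1+\log t-\bar wt^\alpha)=-\frac1{d-1}-\frac1\alpha\log(\alpha\bar w),$$
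with unique maximizer $t_*$. Fix $A>\max(4/t_*,e^{2-\gamma})$.

Set $\Theta(z)=\Psi(-z/\ell,2z/\ell)$. Since $M=\widetilde M-2Y$, we have $\mathbb E[e^{-zM/\ell}\mid\mathcal G]=e^{F(-z/\ell)+\Theta(z)}$. By (5), there are deterministic $\varepsilon_k\to0$ with
$$|\Theta(z)-kTz|\le\varepsilon_k|z|(1+N+kT)\qquad(|z|\le A).\tag{14}$$

The event $\{T>k\}$ has probability at most $e^{-ck^{3/2}}$. Conditioning on its complement changes the $k$-th cumulant of $M$ by at most $e^{O(k\log k)-ck^{3/2}}=o(1)$. Put $G(z)=\mathbb E[e^{\Theta(z)};T\le k]$, and write $[z^k]$ for the Taylor coefficient at $0$. Lemma 5.1 gives
$$\frac{(-1)^kL^da_k+o(1)}{k!\,\ell^k}=[z^k]F(-z/\ell)+[z^k]\log G(z).\tag{15}$$
The first term on the right is $O(L^dA^{-k})$. We shall prove that the second is positive, with
$$[z^k]\log G=e^{(\gamma+o(1))k}.\tag{16}$$
This implies the theorem by Stirling's formula, since
$$\ell^ke^{\gamma k}=(k/e)^{k/(d-1)}\big(2m(\alpha w)^{-1/\alpha}\big)^k .$$

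**Small droplets.** Write $G=G_0+R$, where $G_0=\mathbb E[e^\Theta;T\le\delta]$. On $\{N=0\}$ we have $T=0$ and $\Theta=o(1)$. By (14) and Corollary 4.2, we can fix $\delta<t_*/2$ so small that $G_0\to1$ uniformly on $|z|\le A$. Then $[z^k]\log G_0=O(A^{-k})$. Since $R(0)\to0$, near $z=0$ we have
$$\log G=\log G_0+\sum_{n\ge1}\frac{(-1)^{n-1}}n\Big(\frac R{G_0}\Big)^n.\tag{17}$$

Express $R^n$ as an expectation over independent copies $(\Theta_j,T_j,N_j)$ restricted to $\delta<T_j\le k$. Put $S=\max(1/A,\sum_jT_j)$. Cauchy's estimate on the circle $|z|=1/S$, together with (14), gives
$$\Big|[z^k]\,G_0^{-n}e^{\sum_j\Theta_j}\Big|\le e^{\varepsilon_kk}(eS)^k\prod_{j=1}^n2e^{A\varepsilon_k(1+N_j)}.\tag{18}$$
Define the measure $d\widehat{\mathbb P}=2e^{A\varepsilon_k(1+N)}d\mathbb P$. Hölder's inequality and (2) give $\widehat{\mathbb P}(E)\le C\,\mathbb P(E)^{1-A\varepsilon_k}$ for every event $E$. So $\widehat{\mathbb P}$ satisfies the upper bound in (13).

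**Several large droplets.** If $n\ge2$ and all $T_j>\delta$, strict concavity gives
$$\sum_jT_j^\alpha\ge\Big(\sum_jT_j\Big)^\alpha+(2-2^\alpha)\delta^\alpha .$$
For $0<\theta<1$ and $t>0$ we have
$$1+\log t\le\gamma-\alpha^{-1}\log(1-\theta)+(1-\theta)\bar wt^\alpha,$$
and also $1-\log A<\gamma-1$. Choosing $\theta$ small, we find $\gamma'<\gamma$, independent of $n$, such that
$$1+\log S\le\gamma'+(1-\theta)\bar w\sum_jT_j^\alpha .$$
By the tail bound, $\widehat{\mathbb E}[e^{(1-\theta)k\bar wT^\alpha};\delta<T\le k]\le e^{-ck}$. Hence (18) bounds the total contribution of $n\ge2$ in (17) by $e^{(\gamma'+o(1))k}$.

**One large droplet.** Let $\mathcal E=\{t_*/2\le T\le2t_*,\ N\le k\}$. By (2), $\widehat{\mathbb P}(N>k)$ is superexponentially small in $k$. Since $t_*$ is the unique maximizer, (18) and (13) show that the complement of $\mathcal E$ contributes at most $e^{(\gamma-c)k}$ to $[z^k](R/G_0)$.

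On $\mathcal E$, write $e^\Theta/G_0=e^{kg}$. The function $g$ is analytic and real on the real axis. By (14), $g(z)-Tz\to0$ uniformly on $|z|\le A$ and on $\mathcal E$. Since $1/T<A/2$, there is a real $r=1/T+o(1)$ with $rg'(r)=1$. Put
$$\varphi(u)=g(re^{iu})-g(r)-iu .$$
Then $\varphi(0)=\varphi'(0)=0$, and $\varphi\to e^{iu}-1-iu$ in $C^3[-\pi,\pi]$. In particular $\operatorname{Re}\varphi(u)\le-cu^2$. Rescaling $u$ by $\sqrt k$ and using dominated convergence, we get
$$[z^k]e^{kg}=\frac{e^{kg(r)}}{2\pi r^k}\int_{-\pi}^\pi e^{k\varphi(u)}du=\frac{e^{kg(r)}}{r^k}\,\frac{1+o(1)}{\sqrt{2\pi k}} ,$$
uniformly on $\mathcal E$.

This coefficient is **positive** and equals $(eT)^ke^{o(k)}$, so no cancellation occurs when we average over $\mathcal E$. By (13) and (2), $\mathbb E[(eT)^k;\mathcal E]=e^{(\gamma+o(1))k}$. This proves (16), and hence Theorem 1. ∎

## 7. Proofs of Theorems 2 and 3

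In both theorems, $cL^{d^2/(d+1)}\le v\le L^{d-\eta'}$ for some $\eta'>0$. Put $n_0=mL^d-2mv$, and set $\chi_s=0$ in the case of Theorem 2.

### 7.1 A conditional Gaussian estimate

By finite energy, $\omega$ has at least $cL^d$ isolated vertices except with probability $e^{-cL^d}$. For a small fixed $c_0$, let $\Omega_A\in\mathcal G$ be the event that $N\le v^\alpha$, $\bar Y\le Av$, and
$$\mathbb P(\text{fewer than }c_0L^d\text{ isolated vertices}\mid\mathcal G)\le e^{-c_0L^d}.$$
By (2), Proposition 4.1 and Markov's inequality, $\mathbb P(\Omega_A^c)\le e^{-cA^\alpha v^\alpha}$.

Let $\Xi(a)=\log\mathbb E[e^{aM}\mid\mathcal G]=F(a)+\Psi(a,-2a)$. Lemma 5.1 and (2) give $F'(0)=mL^d+o(1)$ and $F''(0)=\chi L^d+o(1)$. By Proposition 3.6 and Cauchy's estimates, on $\Omega_A$,
$$\Xi'(0)=mL^d-2\bar Y+o(v),\qquad\Xi''(a)=(\chi+o(1))L^d\quad(|a|\le\rho^4).\tag{19}$$

**Lemma 7.1.** Fix $A$ and $B$. Uniformly on $\Omega_A$ and over possible magnetizations $n$ with $|n-n_0|\le Bv$,
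$$\log\mathbb P(M=n\mid\mathcal G)=\min_{-\rho^4\le a\le\rho^4}\big(\Xi(a)-an\big)+O(\log L).$$
The minimum equals $-(1+o(1))\,(n-\Xi'(0))^2/(2\chi L^d)$.

*Proof.* The value of the minimum follows from (19). It is attained at a point $a=O(v/L^d)$ with $\Xi'(a)=n$. Let $\mathbb P_a$ be the conditional law tilted by $e^{aM}$. Since
$$\mathbb P(M=n\mid\mathcal G)=e^{\Xi(a)-an}\,\mathbb P_a(M=n),$$
it suffices to show that $\mathbb P_a(M=n)\ge cL^{-d/2}$.

The tilt has density $e^{o(L^d)}$, and only $o(L^d)$ vertex signs are frozen. So with $\mathbb P_a$-probability $1-o(1)$, at least $c_0L^d/2$ isolated vertices have unfrozen signs. Given everything else, the spins of these vertices are independent with mean $\tanh a$. The resulting conditional mean of $M$ has expectation $n$ and variance at most $\Xi''(a)$. It is therefore within $CL^{d/2}$ of $n$ with probability at least $1/2$. The de Moivre–Laplace local limit theorem finishes the proof. ∎

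### 7.2 The weights

Both measures are obtained by weighting the zero-field Ising model by a function $\mathsf W$ of the magnetization. In Theorem 2, $\mathsf W(n)=\mathbf 1_{\{n=n_0\}}$.

In Theorem 3, summing over the salt gives
$$\mathsf W(n)\propto e^{hn}\,[t^{sL^d}]\,(1+e^\kappa t)^{(L^d+n)/2}(1+t)^{(L^d-n)/2}.$$
The coefficient is at most $\exp\{L^dg_s(n/L^d)\}$, where
$$g_s(x)=\min_{t>0}\Big\{\frac{1+x}2\log(1+e^\kappa t)+\frac{1-x}2\log(1+t)-s\log t\Big\}.$$
By Stirling's formula this bound is sharp up to a power of $L$.

The function $g_s$ is concave, being a minimum of affine functions. Implicit differentiation gives $g_s'(m)=-h_+$ and $g_s''(m)=-1/\chi_s$. The same formula at a general $x$ shows that $g_s''(x)/g_s''(m)\to1$ as $x\to m$, uniformly for $0<s\le1-\eta$. We may therefore normalize $\mathsf W$ so that, for every fixed $B$,
$$\log\mathsf W(n)=-\frac{(n-n_0)^2}{2\chi_sL^d}+o(v^\alpha)\qquad(|n-n_0|\le Bv).$$
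By concavity, $\log\mathsf W(n)\le-cB^2v^\alpha$ outside this range.

In both cases $\mathsf W\le e^{o(v^\alpha)}$. We can thus discard $\Omega_A^c$ for large $A$, as well as the exceptional events in (6) with $y=v$.

We can also discard the global spin flip. If $M\ge0$, then $\mathsf W(-M)\le e^{-cB^2v^\alpha}$ for every fixed $B$. On $\Omega_A$, (19) gives
$$\mathbb P(M<0\mid\mathcal G)\le e^{\Xi(-\rho^4)}\le e^{-c\rho^4L^d}.$$
So it suffices to study $\mathbb P$ weighted by $\mathsf W(M)$.

### 7.3 The droplet volume

Put $\lambda=\bar Y/(mv)$. Multiply the estimate of Lemma 7.1 by $\mathsf W(n)$ and sum over $n$. On $\Omega_A$ this gives
$$\log\mathbb E[\mathsf W(M)\mid\mathcal G]=-\frac{(\Xi'(0)-n_0)^2}{2(\chi+\chi_s)L^d}+o(v^\alpha)=-wv^\alpha\big(\Delta(1-\lambda)^2+o(1)\big).\tag{20}$$

By Proposition 4.1, $\lambda$ satisfies a large deviation principle under $\mathbb P$ with speed $wv^\alpha$ and rate $\lambda^\alpha$. Laplace's principle and (20) yield
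$$\mathbb E\,\mathsf W(M)=\exp\{-wv^\alpha(\min\Phi_\Delta+o(1))\}.$$
They also show that, under the weighted measure, $\lambda$ concentrates on the minimizers of $\Phi_\Delta$, with errors exponentially small in $v^\alpha$. By (6), so does $Y/(mv)$. This proves Theorem 3, and the probability and volume statements of Theorem 2.

### 7.4 Below the threshold

In Theorem 2, let $\Delta<\Delta_c$ and $\ell=v^{1/d}$. Choose the real $a=O(1/\ell)$ with $F'(a)=n_0$, and put $P_0=e^{F(a)-an_0}$.

On $\Omega_A\cap\{N=0\}$ we have $\Psi=O(1)$. Lemma 7.1 therefore gives $\mathbb P(M=n_0)\ge L^{-C}P_0$. On the other hand, (5) gives
$$\mathbb P(M=n_0\mid\mathcal G)\le P_0\,e^{\Psi(a,-2a)}\le P_0\,e^{1+N+C\bar Y/\ell}.$$
By Corollary 4.2, for small $\delta$,
$$\mathbb P(N\ge1,\ \bar Y\le\delta v\mid M=n_0)\le L^Ce^{-cK}\to0 .$$
The event $\bar Y>\delta v$ was excluded in §7.3. Hence $N=0$, and so $H=\emptyset$, with conditional probability tending to one.

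### 7.5 Above the threshold

In Theorem 2, let $\Delta>\Delta_c$. Take $0<\varepsilon'\ll\varepsilon$, and put $y=(1-2\varepsilon')\lambda_\Delta mv$ and $\theta=1-\varepsilon/4$. Choose the side of the cubes in Proposition 4.1(2) so that its bound is $e^{-(1+c_\varepsilon)I(y)}$, with $c_\varepsilon>0$ independent of $\varepsilon'$.

Let $E\in\mathcal G$ be the event that $|\lambda/\lambda_\Delta-1|\le\varepsilon'$ and $\bar Y_Q\le(1-\varepsilon/2)y$ for every such cube $Q$. Outside the exceptional events of (6), $E$ implies the event of Proposition 4.1(2). Hence $\mathbb P(E)\le2e^{-(1+c_\varepsilon)I(y)}$. For $\varepsilon'$ small, (20) then gives $\mathbb P(E\mid M=n_0)\to0$.

With conditional probability tending to one, some cube therefore has $\bar Y_Q>(1-\varepsilon/2)y$. By (6), it contains at least $(1-\varepsilon)|H|$ points of $H$. This completes the proof of Theorem 2. ∎
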